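\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{typearea}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IQbar}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\adeg}{\widehat{\deg}\,}

\begin{document}
\title[Relative Bogomolov for abelian surfaces]{The relative Bogomolov conjecture for abelian surfaces with good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
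We prove the Relative Bogomolov Conjecture for families of abelian surfaces over $\IQbar$ whose fibers have everywhere good reduction. For these families, the torsion points in the relative Manin--Mumford theorem of Gao and Habegger can therefore be replaced by points of small N\'eron--Tate height. The generic fiber may be simple and non-isotrivial with endomorphism ring $\IZ$.

The proof for such fibers does not use equidistribution. We intersect the multiples of a section with the zero section on an arithmetic fourfold, and we show that the archimedean contribution is occasionally large and positive.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be an irreducible quasi-projective variety over $\IQbar$. Let $\cA\to S$ be an abelian scheme of relative dimension $g\ge1$ with a symmetric, relatively ample line bundle, and write $\hat h$ for the fiberwise N\'eron--Tate height. For a closed irreducible subvariety $X\subseteq\cA$ and $\epsilon\ge0$ we put
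\[
X(\epsilon)=\{x\in X(\IQbar):\hat h(x)\le\epsilon\},\qquad \IZ X=\bigcup_{m\in\IZ}[m]X.
\]
Thus $X(0)$ is the set of torsion points on $X$. Gao and Habegger \cite[Theorem~1.1]{GH} proved that $\dim X\ge g$ whenever $\IZ X$ is Zariski dense in $\cA$ and $X(0)$ is Zariski dense in $X$. The \emph{Relative Bogomolov Conjecture} predicts that it is enough for $X(\epsilon)$ to be Zariski dense for each $\epsilon>0$.

We say that $\cA\to S$ \emph{has good reduction} if, for each $s\in S(\IQbar)$, the fiber $\cA_s$ comes from an abelian scheme over the ring of integers of some number field. Our main result is the conjecture for such families of abelian surfaces.

\begin{theorem}\label{MainThm}
Suppose that $g=2$ and that $\cA\to S$ has good reduction. Let $X\subseteq\cA$ be a closed irreducible subvariety with $\IZ X$ Zariski dense in $\cA$. If $X(\epsilon)$ is Zariski dense in $X$ for every $\epsilon>0$, then $\dim X\ge2$.
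\end{theorem}

For sections over a curve we obtain the following consequence, in which $g$ is arbitrary.

\begin{corollary}\label{CorSection}
Suppose that $S$ is a curve and that $\cA$ has a surjective homomorphism onto an abelian scheme of relative dimension $2$ with good reduction. Let $\sigma$ be a section whose multiples are Zariski dense in $\cA$. Then there is $\epsilon>0$ such that $\hat h(\sigma(s))>\epsilon$ for all but finitely many $s\in S(\IQbar)$.
\end{corollary}

The conjecture was formulated by Dimitrov--Gao--Habegger \cite[Conjecture~1.2]{DGH}. It goes back to S.~Zhang \cite{ZhangICM}, who considered sections of simple non-isotrivial families over a curve. For isotrivial families it follows from the theorem of Ullmo and Zhang \cite{Ullmo,ZhangEqui}; see \cite[Proposition~4.1]{DGH}. DeMarco--Mavraki \cite{DM} treated sections of products of elliptic surfaces, and K\"uhne \cite{Kuehne} proved the conjecture for all fibered products of elliptic families. These are the two unconditional classes in the recent work of Nguyen-Dang \cite{ND} on semiabelian schemes; see also \cite{Xue} for the status of the problem. The proofs for products compare the equidistribution measures attached to different polarizations, so they do not apply when the generic fiber has Picard number one. For sections of simple abelian surfaces, Masser--Zannier \cite{MZ} proved the statement about torsion points. To our knowledge, Theorem~\ref{MainThm} is the first result on small points that covers every non-torsion section of a non-isotrivial family with $g\ge2$ and Picard number one.

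We do not prove the full conjecture, and we do not treat families of abelian surfaces with degenerate fibers. We use $g=2$ because the zero section then has dimension complementary to that of an arithmetic surface. We use good reduction in order to work over a projective arithmetic surface without boundary terms.

\subsection{Criterion of small points being dense}
Let $\mathrm{rank}_{\mathrm{Betti}}(X)$ be the generic real rank of the Betti map on $X$, as in \cite[\S1.1]{GH}. The criterion \cite[Theorem~1.3]{GH} extends as follows.

\begin{theorem}\label{ThmCrit}
Let $\cA\to S$ be as in Theorem~\ref{MainThm}, and let $\IZ X$ be Zariski dense in $\cA$. The following are equivalent.
\begin{enumerate}
\item[(i)] $X(\epsilon)$ is Zariski dense in $X$ for every $\epsilon>0$.
\item[(ii)] $X(0)$ is Zariski dense in $X$.
\item[(iii)] $\mathrm{rank}_{\mathrm{Betti}}(X)=4$.
\end{enumerate}
\end{theorem}

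\subsection{Positivity of an arithmetic self-intersection}\label{SubsecSetup}
Let $F$ be a number field. Let $\cY$ be a regular, flat, projective $\cO_F$-scheme whose generic fiber is a geometrically connected curve. Let $\pi\colon\cA\to\cY$ be a principally polarized abelian scheme of relative dimension $2$. We denote by $\overline\cL$ the pullback of the Poincar\'e bundle along the graph of the polarization. It is symmetric and rigidified. We give it the canonical metric, that is, the metric compatible with the rigidification whose curvature is translation invariant on the fibers.

The results above are deduced in \S\ref{SecConclusion} from the next theorem.

\begin{theorem}\label{ThmPos}
Assume that the geometric generic fiber of $\cA\to\cY$ is simple and cannot be defined over $\IQbar$. Let $\sigma$ be a non-torsion section and put $\overline L=\sigma^*\overline\cL$. Then the arithmetic self-intersection number $\overline L^2$ is positive.
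\end{theorem}

Here is the plan of the proof. Let $G$ be the Green function of the flat real $4$-torus underlying a complex fiber of $\cA$, and let $\mu$ be the Betti measure of $\sigma$. By a theorem of Maillot--R\"ossler \cite{MR}, the arithmetic intersection of $m\sigma$ with the zero section is $m^4\overline L^2/8$. Its finite part is almost non-negative. If $\overline L^2\le0$, we deduce in \S\ref{SecArith} that $\int G(m\sigma)\,d\mu\le C/m$ for all $m$, up to a truncation of $G$. This step uses the theorem of Masser--Zannier and Gao--Habegger on torsion points.

We then show that such a bound is impossible. The Fourier coefficients $|\xi|^{-2}$ of $G$ are positive. A saddle point of the $\xi$-th Betti coordinate contributes an oscillation of size $|\xi|^{-3}/m$, and $\sum|\xi|^{-3}$ diverges over a lattice of rank $4$. In \S\ref{SecResonance} we make many of these oscillations resonate. The main work, done in \S\ref{SecSmall}, is to show that the high frequencies cannot cancel them.

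Averaging a Green function over multiples of a point with Fej\'er weights is a device of Elkies and Hindry--Silverman \cite{HS}. Looper--Silverman \cite{LS} used it for abelian surfaces over function fields. Our resonance argument is modeled on $\Omega$-results for the circle problem; see \cite{Sound}.

\subsection{Families with good reduction}
We indicate how to produce examples; this is not used later. The minimal compactification of the moduli space of principally polarized abelian surfaces is projective over $\IZ$ of relative dimension $3$, and its boundary has relative dimension $1$ \cite{FC}. By \cite{GLL}, a high power of an ample line bundle has two sections with no common zero on the boundary. We may modify them by arbitrary sections vanishing on the boundary. For a general choice, their common zeros over $\IQbar$ form a curve which has full monodromy by the Lefschetz theorem. After adding level structure, this curve carries a family with good reduction and generic endomorphism ring $\IZ$. Theorem~\ref{MainThm} applies to each of its non-torsion multisections.

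\subsection{Notation}
We write $e(s)=e^{2\pi is}$ and $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Arithmetic Chow groups are those of \cite{GS}, with rational coefficients. In \S\ref{SecBetti}--\ref{SecResonance} we keep the hypotheses of Theorem~\ref{ThmPos}, and all implied constants may depend on $\cA\to\cY$ and $\sigma$.

\section{The Betti Surface}\label{SecBetti}

In this section we establish the properties of the Betti map of $\sigma$ that we need.

Put $Y=\cY(\IC)$. This is a compact Riemann surface with one component for each embedding of $F$. Fix a conformal Riemannian metric on $Y$, with area measure $\nu$. For $x\in Y$ write $\cA_x=V_x/\Lambda_x$, where $V_x$ is the Lie algebra. The polarization gives a hermitian norm $|\cdot|$ on $V_x$ for which $\Lambda_x$ has covolume $1$.

Cover $Y$ by finitely many coordinate discs $U_j$, each relatively compact in a larger one. Over such a disc we identify $\Lambda_x$ with $\IZ^4$ and $V_x$ with $\IR^4$. A logarithm of $\sigma$ then becomes a real analytic map $b$ to $\IR^4$, the Betti map. Its differential $db_x\colon T_xY\to V_x$ is independent of all choices.

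Choose a coordinate $x$ centered at a given point and a holomorphic frame of $V$. The periods define real linear isomorphisms $\Omega(x)\colon\IR^4\to\IC^2$ that depend holomorphically on $x$, and
\begin{equation}\label{EqLocal}
b(x)-b(0)=\Omega(x)^{-1}f(x)\qquad\text{with $f$ holomorphic and $f(0)=0$.}
\end{equation}
In particular $db_x$ is $\IC$-linear. We denote its image by $\ell(x)$ and put $\mu=|db|^2\nu$. The curvature of $\overline L$ is a positive multiple of $\mu$.

Let $r(x)$ be the minimum of $1$ and the distance from $x$ to the zero set of $db$. Put $t(x)=c_0r(x)|db_x|$, where $c_0>0$ is chosen so that $t\le1$.

\begin{lemma}\label{LemBasic}
\begin{enumerate}
\item[(i)] There is no disc on which $b$ takes values in an affine hyperplane.
\item[(ii)] The zero set of $db$ is finite. We have $|d^2b|\ll|db|/r$ on each $U_j$, and $\mu\{t\le s\}\ll s^2$ for $s>0$.
\item[(iii)] The group $\Lambda_x\cap\ell(x)$ has rank at most $1$ for almost all $x$.
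\end{enumerate}
\end{lemma}

\begin{proof}
Analytic continuation acts on $b$ by affine transformations. Our family has no fixed part over any finite cover, and the multiples of $\sigma$ are Zariski dense. Under these assumptions Andr\'e \cite[Theorem~3]{Andre} shows that the Zariski closure of the monodromy group contains all translations. The affine span of the values of $b$ on a disc equals the span on the universal cover, so it is stable under this group. This proves (i).

By (i), the map $f$ in \eqref{EqLocal} has a finite order of vanishing $k+1$. If $k\ge1$, then $|db|\asymp|x|^k$ and $|d^2b|\ll|x|^{k-1}$ near $0$. There $t\asymp|x|^{k+1}$, and (ii) follows.

If $\Lambda_x\cap\ell(x)$ has rank $2$, then $\cA_x$ contains an elliptic curve. As the geometric generic fiber is simple, $x$ is then an algebraic point. This proves (iii).
\end{proof}

\begin{lemma}\label{LemSaddle}
Every disc in $Y$ contains a non-empty open set of points $x$ with the following property. We have $db_x\ne0$, and $x$ is a non-degenerate saddle point of $\xi\circ b$ for some linear form $\xi$ on $\IR^4$.
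\end{lemma}

\begin{proof}
Center the coordinate at a point where $db\neq0$, and identify $\IR^4$ with $\IC^2$ through $\Omega(0)$. Then $\Omega(x)y=y+x(Ay+B\bar y)+O(|x|^2|y|)$ for complex matrices $A$ and $B$. By \eqref{EqLocal}, the image of $b(x)-b(0)$ in $\IC^2/\ell(0)\cong\IC$ has the form
\[
\alpha x^2+\kappa|x|^2+O(|x|^3).
\]
Choose $\zeta\in\IC^\times$ with $\mathrm{Re}(\zeta\kappa)=0$. If $\alpha\ne0$, the linear form $\mathrm{Re}(\zeta\,\cdot)$ gives a non-degenerate saddle. The condition $\alpha\ne0$ is open.

Suppose that $\alpha$ vanishes at all points of a disc on which $db\ne0$. Then $\partial^2b$ and $\bar\partial^2b$ are linear combinations of $\partial b$ and $\bar\partial b$ in $\IR^4\otimes\IC$. So the span of $\partial b$, $\bar\partial b$ and $\partial\bar\partial b$ is stable under differentiation. It is therefore constant on a disc where its dimension is constant. This dimension is at most $3$, which contradicts Lemma~\ref{LemBasic}(i).
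\end{proof}

Let $\partial_1,\partial_2$ be the real partial derivatives on $U_j$. For $q\in\IR^4$ put $\Phi_q=(b-q)\wedge\partial_1b\wedge\partial_2b$. Then
\begin{equation}\label{EqPhi}
|\Phi_q(x)|\asymp|db_x|^2\,\dist(b(x)-q,\ell(x)).
\end{equation}

\begin{lemma}\label{LemRemez}
There are an integer $n\ge0$ and $c>0$ with the following property. For all $q\in\IR^4$, all $s>0$ and all coordinate discs $D\subseteq U_j$ of radius $\varrho$, we have
\[
\sup_D|\Phi_q|\gg\varrho^n,\qquad
\nu\Big\{x\in D:|\Phi_q(x)|\le s\sup_D|\Phi_q|\Big\}\ll s^c\,\nu(D).
\]
\end{lemma}

\begin{proof}
Suppose first that $\Phi_q=0$. Then $b-q=db(v)$ for a vector field $v$ that is non-zero on a dense open set. Differentiating, we see that $v(x)$ lies in the kernel of the Hessian of $\xi\circ b$ whenever $\xi$ kills $\ell(x)$. This contradicts Lemma~\ref{LemSaddle}.

So the $\Phi_q$ form an affine subspace, not containing $0$, of a finite dimensional space of real analytic maps near $\overline U_j$. In particular $\|\Phi_q\|\gg1$ for a fixed norm on this space. By compactness there is $n$ such that the degree $n$ Taylor polynomial of $\Phi_q$ at any point of $\overline U_j$ has norm $\gg\|\Phi_q\|$.

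Rescale $D$ to the unit disc. The Taylor polynomial at the center then has norm $\gg\varrho^n\|\Phi_q\|$, and the remainder is $O(\varrho^{n+1}\|\Phi_q\|)$ on a fixed complex neighborhood of the closed unit disc. This gives the first claim for small $\varrho$, and compactness gives it for the other $\varrho$. It also shows that the rescaled maps $\Phi_q/\sup_D|\Phi_q|$ lie in a compact family of non-zero holomorphic maps on a fixed complex neighborhood. The Weierstrass preparation theorem gives the second claim uniformly near each member of this family.
\end{proof}

Fix $R\ge1$. For $m\ge1$, let $d_m(x)$ be the minimum of $1$ and of the numbers $\dist(y,\ell(x))$, where $y$ runs over the logarithms of $m\sigma(x)$ with $|y|\le R+1$. On $U_j$ these logarithms are among $O_R(m^4)$ functions $mb-\lambda$ with $\lambda\in\IZ^4$. So \eqref{EqPhi} and Lemma~\ref{LemRemez} give $\nu\{d_m\le s\}\ll_Rm^4s^c$ for $s<1$. Splitting at $s=(2m)^{-7/c}$, we obtain for every measurable $Z\subseteq Y$
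\begin{equation}\label{EqLog}
\int_Y\log\frac1{d_m}\,d\nu\ll_R\log(2m),\qquad
\int_Z\log\frac1{d_m}\,d\mu\ll_R\mu(Z)\log(2m)+m^{-2}.
\end{equation}

\section{Intersection with the Zero Section}\label{SecArith}

We begin by decomposing the Green function of a fiber according to scale. On a Euclidean space of dimension $4$ put, for $\delta>0$,
\[
k_\delta(y)=\frac{4\delta^4}{(\delta^2+|y|^2)^3},\qquad
h_\delta(y)=\int_0^\delta k_s(y)\frac{ds}s=\frac{\delta^4}{|y|^2(\delta^2+|y|^2)^2}.
\]
The integral of $k_\delta$ is $2\pi^2\delta^2$ over the whole space, and $2\pi$ over a plane through $0$. Its Fourier transform is positive, because $k_\delta$ is a positive superposition of Gaussians.

For $z\in\cA_x$ let $K_\delta(z)$ be the sum of $k_\delta(y)$ over all logarithms $y\in V_x$ of $z$. Put
\[
G^\delta=\int_\delta^\infty(K_s-2\pi^2s^2)\frac{ds}s,\qquad G=G^0 .
\]
The Fourier transform of $|y|^{-2}$ in dimension $4$ is $|\xi|^{-2}$. By Poisson summation, $G$ has the Fourier series $\sum|\xi|^{-2}e(\xi(y))$ on $\cA_x$, where $\xi$ runs over the non-zero vectors of the dual lattice. Thus $G$ has mean zero, its Laplacian is constant away from the origin, and $G-|y|^{-2}$ is smooth near the zero section. For $0<\delta\le1$ we have $|G^\delta|\ll\delta^{-2}$.

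With $n$ as in Lemma~\ref{LemRemez}, define
\[
\delta(m)=(2m)^{-n-2},\qquad I(m)=\int_YG^{\delta(m)}(m\sigma(x))\,d\mu(x).
\]
The rest of this section proves the following bound.

\begin{proposition}\label{PropArith}
If $\overline L^2\le0$, there is $C_1>0$ such that $I(m)\le C_1/m$ for all $m\ge1$.
\end{proposition}

Let $[0]$ be the zero section. We use the following special case of the main results of \cite[\S1]{MR}, where $\cA$ is identified with its dual.

\begin{theorem}[Maillot--R\"ossler]\label{ThmMR}
There is a Green current $\mathfrak g$ for $[0]$ such that $[2]_*\mathfrak g=\mathfrak g$ modulo the images of $\partial$ and $\bar\partial$, and such that
$([0],\mathfrak g)=\frac18\hat c_1(\overline\cL)^2$ in $\widehat{\mathrm{CH}}{}^2(\cA)$.
\end{theorem}

\subsection{A representative on the blow-up}
Let $\Lie$ be the normal bundle of $[0]$ with the metric $|\cdot|$, and let $\varkappa$ be its first Chern form. Choose a smooth function $0\le\rho\le1$ on $\cA(\IC)$ that vanishes exactly on $[0]$ and equals $|y|^2$ near $[0]$, in exponential coordinates. Let $\chi$ be a cutoff function that is $1$ near $[0]$ and is supported where $\rho=|y|^2$. We take both invariant under complex conjugation, and put $u=\log\rho$.

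Let $\beta\colon\tilde\cA\to\cA$ be the blow-up along $[0]$, with exceptional divisor $E$. Metrize $\cO(E)$ by $\|1_E\|^2=\rho$, and put $\overline Q=\det\overline{\Lie}\otimes\overline\cO(-E)$. On $E$ this is the universal quotient line bundle of $\overline\Lie$. Away from $E$ we have $c_1(\overline Q)=\varkappa+dd^cu$.

Let $\Theta$ be the curvature of $\overline\Lie$. Near $E$ put $\vartheta=\frac i{2\pi}\langle\Theta y,y\rangle/|y|^2$. The standard curvature formula for a projective bundle reads
\begin{equation}\label{EqFS}
dd^cu=\omega_{\mathrm{FS}}-\vartheta,
\end{equation}
where $\omega_{\mathrm{FS}}\ge0$ is the relative Fubini--Study form. The base is a curve, so $dd^c\vartheta$ can be computed on the fibers $\mathbb P^1$. One finds $dd^c\vartheta=(\varkappa-2\vartheta)\wedge\omega_{\mathrm{FS}}$. By \eqref{EqFS} this equals $-c_1(\overline\cO(E))\wedge c_1(\overline Q)$. Hence the curvature of
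\[
\hat\alpha=\hat c_1(\overline\cO(E))\,\hat c_1(\overline Q)+(0,\chi\vartheta)
\]
vanishes near $E$. Since $Q$ has degree $1$ on the fibers of $E\to[0]$, pushing forward cycles and currents gives
\[
\beta_*\hat\alpha=([0],g_0),\qquad g_0=-u\,(\varkappa+dd^cu)+\chi\vartheta .
\]
Thus $g_0$ is a Green current for $[0]$ with smooth curvature. So we may assume that $\mathfrak g=g_0+\gamma$ for a smooth real $(1,1)$-form $\gamma$ on $\cA(\IC)$.

The class $\beta^*([0],g_0)-\hat\alpha$ has curvature zero, and its image in $\mathrm{CH}^2(\tilde\cA)$ is zero by the excess intersection formula. So it comes from $H^{1,1}(\tilde\cA(\IC))$. This space is the direct sum of $\beta^*H^{1,1}(\cA(\IC))$ and the span of the components of $E(\IC)$. Applying $\beta_*$ shows that the first summand contributes zero. Therefore
\begin{equation}\label{EqClass}
\tfrac18\beta^*\hat c_1(\overline\cL)^2=\hat\alpha+(0,\beta^*\gamma)+(0,\gamma_E),
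\end{equation}
where $\gamma_E$ is a closed form whose class is a linear combination of the components of $E(\IC)$.

\subsection{The finite part}
Put $\tau=m\sigma$. After finitely many blow-ups of $\cY$ in closed points, $\tau$ lifts to a morphism $\tilde\tau$ to $\tilde\cA$. Let $D_m=\tilde\tau^*E$, an effective divisor.

\begin{lemma}\label{LemFinite}
The degree of $D_m$ on the generic fiber is $O(1)$, and $\adeg(\tilde\tau^*\overline Q|_{D_m})\ge-O(\log(2m))$.
\end{lemma}

\begin{proof}
On each component of $D_m$, the bundle $\tilde\tau^*\overline Q$ is a quotient of $\overline\Lie$. Its degree is therefore non-negative on curves contracted in $\cY$. On the strict transform of a given curve in $\cY$, its degree is bounded below independently of $m$. It remains to bound the number of such curves and their multiplicities.

A horizontal component comes from a point where $\sigma$ is torsion. There are only finitely many of these by \cite[Theorem~1.1]{GH}, which in this case is due to Masser--Zannier \cite{MZ}. Their multiplicities are bounded because multiplication by an integer is \'etale in characteristic $0$.

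If $\sigma$ is torsion along a vertical curve, then $L$ has degree $0$ on this curve. As $L$ has positive degree on the generic fiber, the curve lies in one of the finitely many reducible fibers. Let $v$ be its valuation, and write $v(\tau)$ for the order of vanishing of $\tau$ along it. Choose $m_1\ge1$ such that $m_1\sigma$ lies in a subgroup of the formal group on which the logarithm is an isometry. Then $v(m\sigma)\le v(mm_1\sigma)=v(m_1\sigma)+v(m)\ll\log(2m)$.
\end{proof}

Pull \eqref{EqClass} back along $\tilde\tau$ and take degrees. Since $\tau^*\overline\cL=m^2\overline L$, we get
\[
\frac{m^4}8\overline L^2=\adeg(\tilde\tau^*\overline Q|_{D_m})+\frac12\int_Y\tau^*(g_0+\gamma)+O(1).
\]
Here and below we integrate over the complement of the zeros of $\tau$. If $\overline L^2\le0$, it follows that
\begin{equation}\label{EqUpper}
\int_Y\tau^*(g_0+\gamma)\le O(\log(2m)).
\end{equation}

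\subsection{The archimedean part}
Let $\omega$ be the multiple of $c_1(\overline\cL)$ that restricts to $dd^c|y|^2$ on the fibers. Then $\tau^*\omega=m^2\mu/\pi$. Consider the smooth form
\[
\gamma'=\gamma-\Big(G-\frac1\rho\Big)\omega+(1-\chi)\frac{dd^c\rho-\omega}\rho .
\]

\begin{lemma}\label{LemExact}
We have $\int_Y\tau^*\gamma'=O(m)$.
\end{lemma}

\begin{proof}
On a fiber $\cA_x$ we have $dd^c\rho=\omega$ on the support of $\chi$. We also have $dd^c\rho/\rho=-u\,dd^cu+dd^c(u+u^2/2)$. So away from the origin
\begin{equation}\label{EqFiber}
\gamma'|_{\cA_x}=(g_0+\gamma)-G\omega+dd^c(u+u^2/2).
\end{equation}
By Theorem~\ref{ThmMR}, the form $dd^c(\gamma'|_{\cA_x})$ is therefore translation invariant. It is also exact, so it vanishes.

Let $\varphi$ be a smooth family of translation invariant $(1,1)$-forms on the fibers, and let $\varphi'$ be a $(1,1)$-form on $Y$. Then $\pi^*\varphi'\wedge\varphi$ is a closed $(2,2)$-form, and $[2]^*$ multiplies it by $4$. Since $[2]_*\mathfrak g=\mathfrak g$, it pairs to zero with $\mathfrak g$. Varying $\varphi'$ gives $\int_{\cA_x}(g_0+\gamma)\wedge\varphi=0$ for all $x$. The other two terms of \eqref{EqFiber} also pair to zero with $\varphi$, because $G$ has mean zero and by Stokes's theorem.

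By Hodge theory, $\gamma'|_{\cA_x}=\bar\partial\zeta_x+\partial\bar\zeta_x$ for $(1,0)$-forms $\zeta_x$ depending smoothly on $x$. Extend them to a $(1,0)$-form $\zeta$ on $\cA(\IC)$. The form $\gamma'-\bar\partial\zeta-\partial\bar\zeta$ has the same integral along $\tau$ as $\gamma'$, and it vanishes on the fibers. So each of its terms contains a differential from the base. As $d\tau=O(m)$, its pullback is $O(m)\nu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropArith}]
We may assume that $m$ is large. Put $\epsilon=\delta(m)^4/3$, and let $\phi$ be a primitive of $1+\log(e^u+\epsilon)$ as a function of $u$. From $dd^c\rho=\rho(dd^cu+du\wedge d^cu)$ we obtain
\[
-u\,dd^cu+dd^c\phi(u)=\frac{dd^c\rho}{\rho+\epsilon}+a_\epsilon\,dd^cu,\qquad
a_\epsilon=\log\Big(1+\frac\epsilon\rho\Big)+\frac\epsilon{\rho+\epsilon}.
\]
We pull this identity back along $\tau$ and integrate. The function $\phi(u)-(1+\log\epsilon)u$ is smooth, so Lemma~\ref{LemFinite} and the Poincar\'e--Lelong formula give $\int\tau^*dd^c\phi(u)=O(\log m)$. Near $[0]$ we have $0\le a_\epsilon\ll1+|u|$ and $dd^cu\ge-\vartheta$. Away from $[0]$ we have $a_\epsilon\ll\epsilon$ and $\tau^*dd^cu=O(m^2)\nu$. Finally $\int|u\circ\tau|\,d\nu\ll\log m$ by \eqref{EqLog}. Thus \eqref{EqUpper} implies
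\begin{equation}\label{EqUpper2}
\int_Y\tau^*\Big(\frac{dd^c\rho}{\rho+\epsilon}+\gamma\Big)\le O(\log m).
\end{equation}

Put $G_\epsilon=G-1/\rho+1/(\rho+\epsilon)$. Up to a form of size $O(\epsilon)$, the form in \eqref{EqUpper2} is
\[
G_\epsilon\omega+\gamma'+\chi\frac{dd^c\rho-\omega}{\rho+\epsilon}.
\]
In a holomorphic frame near $[0]$, both $dd^c\rho$ and $\omega$ are the hermitian square of a form $dy+O(|y|)dx$, up to $O(|y|^2)\nu$. Hence on the support of $\chi\circ\tau$
\[
|\tau^*(dd^c\rho-\omega)|\ll(m|db|\rho^{1/2}+\rho)\,\nu\ll m\mu+m\rho\nu .
\]
We also have $1/(\rho+\epsilon)\le G_\epsilon+O(1)$. With Lemma~\ref{LemExact} we conclude that
\[
\Big(\frac{m^2}\pi-O(m)\Big)\int_YG_\epsilon\circ\tau\,d\mu\le O(m).
\]
It remains to compare the two truncations. Write $\delta=\delta(m)$. Where $\rho=|y|^2$ we have $h_\delta(y)\ge\epsilon/(\rho(\rho+\epsilon))$, by the choice of $\epsilon$. Elsewhere $\epsilon/(\rho(\rho+\epsilon))=O(\epsilon)$. So $G^\delta\le G_\epsilon+O(\delta^2)$ everywhere, and the proposition follows.
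\end{proof}

\section{Small Scales}\label{SecSmall}

We now show that the small scales of $G$ cannot make a large negative contribution to $I(m)$ on average. This section and the next use no arithmetic.

For a large parameter $M$ put
\[
w(s)=\max\Big\{0,\frac1{\log(|s|+3)}-\frac1{\log M}\Big\},\qquad W=\sum_{m\ge1}\frac{w(m)}m=\log\log M+O(1).
\]
A \emph{Riesz product} is a finite product $P(m)=\prod_j(1+\cos2\pi m\theta_j)$ with $\theta_j\in\IR/\IZ$. It satisfies $0\le P(m)\le P(0)$. Moreover $P(m)=\sum_\theta p_\theta e(m\theta)$ with $p_\theta=p_{-\theta}\ge0$ and $p_0\ge1$.

Let $a\colon\IZ\to\IR$ be even, finitely supported and convex on $m\ge0$. Then $\hat a(s)=\sum_ma(m)e(ms)$ is a non-negative combination of Fej\'er kernels. So if $f(y)=\sum_\xi c_\xi e(\xi(y))$ has summable coefficients $c_\xi\ge0$, then
\begin{equation}\label{EqFejer}
\sum_{m\in\IZ}a(m)P(m)f(my)=\sum_{\xi,\theta}c_\xi\,p_\theta\,\hat a(\xi(y)-\theta),
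\end{equation}
and every term on the right is non-negative.

For $0<\delta_0<1$ we cut the scales at $\delta_1(x)=\delta_0t(x)^{1/2}$ and put
\[
J(m)=\int_YG^{\delta_1(x)}(m\sigma(x))\,d\mu(x).
\]
The integral converges for all $m\in\IZ$, since $\int t^{-s}d\mu<\infty$ for $s<2$ by Lemma~\ref{LemBasic}(ii).

\begin{proposition}\label{PropSmall}
Let $P$ be a Riesz product and let $\delta_0$ be small enough in terms of $P$. Then for all large $M$
\[
\sum_{m\ge1}w(m)P(m)\big(I(m)-J(m)\big)\ge-W .
\]
\end{proposition}

Applying \eqref{EqFejer} directly to $K_\delta$ loses too much, because the term $m=0$ has size $\delta^{-2}$. We therefore spread $K_\delta$ along the tangent plane $\ell(x)$.

Let $R\ge1$. Let $\psi$ be a smooth radial probability density on the Euclidean plane, supported in the disc of radius $R$, with non-negative Fourier transform. We obtain $\psi$ by rescaling a fixed convolution square, so that $\psi\ll R^{-2}$. If $db_x\ne0$, define for $z\in\cA_x$
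\[
B_\delta(x,z)=\int_{\ell(x)}K_\delta(z+\exp v)\,\psi(v)\,dv .
\]
The function $B_\delta(x,\cdot)-2\pi^2\delta^2$ is even and has non-negative Fourier coefficients.

We attach to a pair $(x,\delta)$ the number $N=1/(t(x)\delta)$ and the weight
\[
w_N(m)=w\big(|m|+N^{3/2}\log(|m|+3)\big).
\]
If $\delta\le\delta_1(x)$, then $N\ge1/\delta_0$. We abbreviate
\[
\iint f=\int_Y\int_0^{\delta_1(x)}f(x,\delta)\,\frac{d\delta}\delta\,d\mu(x).
\]

\begin{lemma}\label{LemWeights}
The sequence $w_N$ is convex on $m\ge0$. If $N$ and $M$ are larger than an absolute constant, then for all $m\ge1$
\[
w_N(m)\le\frac{w(m)}{1+\min\{1/5,\,N^{1.1}/m\}},\qquad\text{and}\qquad
\sum_{m\ge1}\big(w(m)-w_N(m)\big)\ll N^{3/2}W .
\]
\end{lemma}

\begin{proof}
A convex non-increasing function of a concave function is convex. Put $l=\log(m+3)$ and $l^*=\log(m+3+N^{3/2}l)$. Then $w_N(m)\le w(m)\,l/l^*$. If $m+3\le N^{1.25}$, then $l^*\ge1.2\,l$. Otherwise
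\[
\frac{l^*}l-1\ge\frac12\min\Big\{\frac1l,\frac{N^{3/2}}{m+3}\Big\}\ge\frac{N^{1.1}}m .
\]
Finally, $w(m)-w_N(m)$ is at most $N^{3/2}/((m+3)l)$ by convexity, and it vanishes for $m\ge M$.
\end{proof}

The next lemma says that the decrease from $w$ to $w_N$ pays for replacing $K_\delta$ by $B_\delta$. Put
\[
\mathcal B(m)=\iint w_N(m)B_\delta(x,m\sigma(x)),\qquad
\mathcal K(m)=\iint\mathbf 1_{\delta\ge\delta(m)}K_\delta(m\sigma(x)).
\]

\begin{lemma}\label{LemCompare}
Let $\delta_0$ be small enough in terms of $R$. Then $\mathcal B(m)\le w(m)\mathcal K(m)+O(m^{-1.05})$ for all $m\ge1$. The implied constant depends on $R$ and $\delta_0$ but not on $M$.
\end{lemma}

We first deduce the proposition.

\begin{proof}[Proof of Proposition~\ref{PropSmall}]
On the set where $\delta_1(x)<\delta(m)$, the integrand of $I(m)-J(m)$ is $O(\delta_1^{-2})$. By Lemma~\ref{LemBasic}(ii), this set contributes $O(m^{-2})$. Hence
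\[
I(m)-J(m)\ge\mathcal K(m)-\iint2\pi^2\delta^2-O(m^{-2}).
\]
By Lemma~\ref{LemCompare}, the sum in the proposition is therefore at least
\begin{multline*}
\iint\sum_{m\ge1}w_N(m)P(m)\big(B_\delta(x,m\sigma(x))-2\pi^2\delta^2\big)\\
-P(0)\iint2\pi^2\delta^2\sum_{m\ge1}\big(w(m)-w_N(m)\big)-O(1),
\end{multline*}
where $O(1)$ is independent of $M$. By Lemma~\ref{LemWeights}, the second double integral is
\[
\ll W\iint t^{-3/2}\delta^{1/2}\ll\delta_0^{1/2}W .
\]
By \eqref{EqFejer}, the first one is at least $-\frac12P(0)\iint w_N(0)B_\delta(x,0)$.

For $\delta\le1$, the contribution of $\lambda\in\Lambda_x$ to $B_\delta(x,0)$ is $O_R((1+|\lambda|)^{-6})$. So $B_\delta(x,0)$ is bounded, and
\[
\lim_{\delta\to0}B_\delta(x,0)=2\pi\sum_{\lambda\in\Lambda_x\cap\ell(x)}\psi(\lambda).
\]
Non-zero lattice vectors have length $\gg1$, because $Y$ is compact. By Lemma~\ref{LemBasic}(iii), the limit is thus $\ll1/R$ for almost all $x$, with a constant independent of $R$.

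We have $w_N(0)\le1/\log N$, and $w_N(0)=0$ for $N\ge M$. So the measure $W^{-1}w_N(0)\,d\delta/\delta$ on $(0,\delta_1(x)]$ has mass at most $2$ for large $M$. Its mass outside any neighborhood of $0$ tends to $0$ as $M\to\infty$. Fatou's lemma now gives
\[
\limsup_{M\to\infty}\frac1W\iint w_N(0)B_\delta(x,0)\ll\frac1R .
\]
We choose first $R$ large in terms of $P(0)$, and then $\delta_0$ small. Since $W\to\infty$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LemCompare}]
Constants may depend on $R$ in this proof. The symbol $o(1)$ refers to $m\to\infty$ and is uniform in $x$.

\smallskip\noindent\emph{Step 1: the zeros of $db$.}
Since $h_1(y)\le\min\{|y|^{-2},|y|^{-6}\}$, we have
\[
\int_0^1B_\delta(x,m\sigma(x))\frac{d\delta}\delta\ll1+\log\frac1{d_m(x)} .
\]
By \eqref{EqLog}, each $\mathcal B(m)$ is bounded independently of $M$. So we may assume that $m$ is large in terms of $R$ and $\delta_0$. Put $Y_m=\{t\ge m^{-0.55}\}$. By \eqref{EqLog} and Lemma~\ref{LemBasic}(ii), the complement of $Y_m$ contributes $O(m^{-1.1}\log m)$ to $\mathcal B(m)$. Let $\mathcal B'(m)$ be the contribution of $Y_m$. We will show that $\mathcal B'(m)\le w(m)\mathcal K(m)$.

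Note for later use that if $t(x)\ge m^{-0.55}/4$ and $N\ge m^{0.9}$, then $\delta\le\delta_1(x)$.

\smallskip\noindent\emph{Step 2: sliding along the curve.}
Let $x\in Y_m$ and put $\eta=1/(mt(x))\le m^{-0.45}$. For $v\in\ell(x)$ with $|v|\le R$, let $x'$ be the image of $db_x^{-1}(v)/m$ under the Riemannian exponential map. Then $\dist(x,x')\ll\eta r(x)$, and Lemma~\ref{LemBasic}(ii) gives
\begin{equation}\label{EqSlide}
mb(x')=mb(x)+v+O(\eta).
\end{equation}
Between $x$ and $x'$, the quantities $|db|$ and $t$ and the norm on $\IR^4$ change by factors $1+O(\eta)$.

Put $\delta'=\delta\,\delta_1(x')/\delta_1(x)$. We have $k_\delta(y+y')\le e^{3|y'|/\delta}k_\delta(y)$ and $\eta\le\eta/\delta=N/m$. Changing $\delta$ or the norm by a factor $1+O(\eta)$ changes $k_\delta$ by such a factor. Therefore
\[
K_\delta(m\sigma(x)+\exp v)\le e^{O(N/m)}K_{\delta'}(m\sigma(x')).
\]
For fixed $x$ we have $dv=(1+O(\eta))m^2d\mu(x')$ and $|v|=m|db_{x'}|\,\dist(x,x')+O(\eta)$. As $\psi$ is radial and Lipschitz with integral $1$, the image of $\psi(v)\,dv\,d\mu(x)$ under $(x,v)\mapsto x'$ is at most $(1+O(\eta))\,d\mu(x')$.

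Let $f\ge0$ be a measurable function of $N$ supported in $N\le m$, and let $f^*(N)$ be its supremum on $[N/2,2N]$. The substitution $(x,\delta)\mapsto(x',\delta')$ yields
\begin{equation}\label{EqRegular}
\iint\mathbf 1_{Y_m}f(N)B_\delta(x,m\sigma(x))\le\iint f^*(N)\,e^{CN/m}K_\delta(m\sigma(x)),
\end{equation}
where $C$ depends on $R$ but not on $\delta_0$.

\smallskip\noindent\emph{Step 3: isolating the finest scales.}
Let $\delta_*(x)=m^{-0.95}/t(x)$ be the scale at which $N=m^{0.95}$. For $N\ge m^{0.95}/10$, Lemma~\ref{LemWeights} gives $w_N(m)\le\frac56w(m)$. The scales $\delta\le\delta_*$ sum to $h_{\delta_*}$. If $|y|\ge10\delta_*$, then $h_{10\delta_*}(y)\ge2500\,h_{\delta_*}(y)$. Consequently
\[
h_{\delta_*}(y)\le\frac{\mathbf 1_{|y|\le10\delta_*}}{|y|^2}+\frac1{100}\int_{\delta_*}^{10\delta_*}k_\delta(y)\frac{d\delta}\delta .
\]
Define $f(N)=(1+\min\{1/5,N^{1.1}/m\})^{-1}$ for $N<m^{0.95}/10$. Put $f(N)=0.85$ for $m^{0.95}/10\le N\le m^{0.95}$, and $f(N)=0$ for larger $N$. Then
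\[
\mathcal B'(m)\le w(m)\Big(\iint\mathbf 1_{Y_m}f(N)B_\delta(x,m\sigma(x))+\frac56\,\Sigma\Big),
\]
where
\[
\Sigma=\int_{Y_m}\sum_{\exp y=m\sigma(x)}\int_{\ell(x)}\frac{\mathbf 1_{|y+v|\le10\delta_*(x)}}{|y+v|^2}\,\psi(v)\,dv\,d\mu(x).
\]

Choose $\delta_0$ so small that $2CN\le(N/2)^{1.1}$ for $N\ge1/\delta_0$. For large $m$ we then have $f^*(N)e^{CN/m}\le1$ for all $N\ge1/\delta_0$. The same quantity is at most $0.9$ for $N\ge m^{0.92}$, and it is zero for $N>2m^{0.95}$. Moreover, $N\le2m^{0.95}$ implies $\delta\ge\delta(m)$. So \eqref{EqRegular} gives
\[
\mathcal B'(m)\le w(m)\Big(\mathcal K(m)-\Sigma'+\frac56\,\Sigma\Big),
\]
where
\[
\Sigma'=\iint\Big(\tfrac1{10}\mathbf 1_{m^{0.92}\le N\le2m^{0.95}}+\mathbf 1_{N>2m^{0.95},\ \delta\ge\delta(m)}\Big)K_\delta(m\sigma(x)).
\]
It remains to prove that $\frac56\Sigma\le\Sigma'$.

\smallskip\noindent\emph{Step 4: close approaches to the zero section.}
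Both $\Sigma$ and $\Sigma'$ are integrals over the covering space $\tilde Y=\{(x,y):y\in V_x,\ \exp y=m\sigma(x)\}$ of $Y$. We measure lengths on $\tilde Y$ by $m|db|$, so that its area measure is $m^2\mu$.

Let $Z$ be the set of $(x,y)\in\tilde Y$ with $t(x)\ge m^{-0.55}/2$ and $|y|\le11\delta_*(x)$. Let $Z_0\subseteq Z$ be a maximal subset whose points have mutual distance at least $1$. The open balls of radius $1/2$ around the points of $Z_0$ are disjoint. Since $\eta=m^{-0.05}\delta_*$, formula \eqref{EqSlide} shows that the balls of radius $R+2$ around them cover the set where the integrand of $\Sigma$ is non-zero. So it suffices to compare the contributions of one point $z_1=(x_1,y_1)\in Z_0$.

Let $D$ be a coordinate disc lying between the balls of radii $R+2$ and $R+3$ around $z_1$. We now write $\delta_*$ for $\delta_*(x_1)$, so $\delta_*\le2m^{-0.4}$. On $D$ we have $y=mb-\lambda$ for a fixed $\lambda\in\IZ^4$. By Lemma~\ref{LemBasic}(ii), this map is within $o(1)$ of an affine isometric embedding, in the $C^1$ sense. Decompose $y=y^T+y^\perp$ with $y^T\in\ell(x)$ and $y^\perp\perp\ell(x)$.

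Let $\Delta\le11\delta_*$ be the minimum of $|y|$ on $D$, for the norm at $x_1$. It is attained at a point $z_2$ at distance $O(\delta_*)$ from $z_1$. At $z_2$ the vector $y$ is orthogonal to $\ell$ for that norm. So $H=\sup_D|y^\perp|$ satisfies $H\ge\Delta/2$. The coordinate radius of $D$ is $\gg1/m$, so \eqref{EqPhi} and Lemma~\ref{LemRemez} also give $H\ge\delta(m)$. Put
\[
T=\log^+\frac{\delta_*}{\max\{\Delta,\delta(m)\}} .
\]

On $D$, the inner integral in $\Sigma$ is at most
\[
2\pi\big(\psi(y^T)+o(1)\big)\log^+\frac{11\delta_*}{|y^\perp|}\le2\pi\big(\psi(y^T)+o(1)\big)\Big(T+\log22+\log\frac H{|y^\perp|}\Big).
\]
We have $\int_D\psi(y^T)m^2d\mu=1+o(1)$. As $|db|$ is almost constant on $D$, the second part of Lemma~\ref{LemRemez} gives $\int_D\log(H/|y^\perp|)\,m^2d\mu=O(1)$. So the contribution of $D$ to $\Sigma$ is at most
\begin{equation}\label{EqCost}
2\pi m^{-2}\big((1+o(1))T+O(1)\big).
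\end{equation}

On the other hand, $|y|\le(1+o(1))(\Delta+\dist(\cdot,z_2))$ on $D$. So for $1000\Delta\le\delta\le m^{0.02}\delta_*$, the integral of $k_\delta(y)\,m^2d\mu$ over the ball of radius $1/2$ around $z_1$ is at least $0.95\cdot2\pi$. On this ball, the scales $m^{0.01}\delta_*\le\delta\le m^{0.02}\delta_*$ enter $\Sigma'$ with weight $1/10$. The scales $1000\max\{\Delta,\delta(m)\}\le\delta\le\delta_*/3$ enter with weight $1$. Hence the contribution of the ball to $\Sigma'$ is at least
\[
0.95\cdot2\pi m^{-2}\big(0.001\log m+T-\log3000\big).
\]
For large $m$ this exceeds $5/6$ times \eqref{EqCost}. Summing over $Z_0$ gives $\frac56\Sigma\le\Sigma'$.
\end{proof}

\section{Resonance}\label{SecResonance}

We now choose a Riesz product for which the remaining scales contribute a large positive amount.

\begin{proposition}\label{PropResonance}
For every $C>0$ there is a Riesz product $P$ with the following property. If $\delta_0$ is small enough, then for all large $M$
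\[
\sum_{m\ge1}w(m)P(m)J(m)\ge Cp_0W .
\]
\end{proposition}

\begin{proof}
Fix one of the discs $U=U_j$ and a norm on the dual of $\IR^4$. Non-degenerate saddles persist under small perturbations. So by Lemma~\ref{LemSaddle} there is a non-empty open cone $\mathcal C$ of linear forms such that, for each $\xi\in\mathcal C$, the function $\xi\circ b$ has a saddle point in $U$. We can arrange that $|db|\gg1$ at this point and that the Hessian determinant has absolute value $\asymp|\xi|^2$. Let $\theta_\xi$ be the critical value.

By the Morse lemma, there are local coordinates with $\xi\circ b-\theta_\xi=s_1s_2$ and $\mu\gg|\xi|^{-1}ds_1ds_2$. So the image of $\mu|_U$ under $\xi\circ b-\theta_\xi$ is at least $c_1|\xi|^{-1}\log(1/|s|)\,ds$ near $s=0$. The neighborhood depends on $\xi$, but $c_1>0$ does not. Now $\hat w\ge0$ has integral at most $1$ over $\IR/\IZ$, and
\[
\int_{\IR/\IZ}\hat w(s)\log\frac1{|2\sin\pi s|}\,ds=W .
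\]
It follows that
\begin{equation}\label{EqSpike}
\int_U\hat w(\xi\circ b-\theta_\xi)\,d\mu\ge c_1|\xi|^{-1}W-O_\xi(1).
\end{equation}

Let $\Xi$ be a finite set of integral vectors in $\mathcal C$, and put $P(m)=\prod_{\xi\in\Xi}(1+\cos2\pi m\theta_\xi)$. For $\theta=\theta_\xi$, write $P(m)=(1+\cos2\pi m\theta)P'(m)$, and let $p'$ denote the coefficients of $P'$. Then $p_0=p_0'+p'_\theta$ and $p_\theta\ge p'_\theta+p_0'/2$. Hence $p_{\theta_\xi}\ge p_0/2$.

All Fourier coefficients of $G^{\delta_1(x)}$ are non-negative. The coefficient at $\xi\neq0$ differs from that of $G$ by at most $\pi^2\delta_0^2$. If $\delta_0$ is small in terms of $\Xi$, it is therefore $\gg|\xi|^{-2}$ for $\xi\in\Xi$ and $x\in U$. We apply \eqref{EqFejer} with $a=w$, integrate over $Y$, and keep only the terms with $x\in U$, $\xi\in\Xi$ and $\theta=\theta_\xi$. With \eqref{EqSpike} this gives
\[
w(0)P(0)J(0)+2\sum_{m\ge1}w(m)P(m)J(m)\ge c_2\,p_0W\sum_{\xi\in\Xi}|\xi|^{-3}-O_\Xi(1),
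\]
where $c_2>0$ is independent of $\Xi$. The first term on the left is bounded as $M\to\infty$. The sum of $|\xi|^{-3}$ over the integral vectors of an open cone in $\IR^4$ diverges. So we may choose $\Xi$ with $c_2\sum_{\xi\in\Xi}|\xi|^{-3}>2C$.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmPos}}
Suppose that $\overline L^2\le0$, and let $C_1$ be as in Proposition~\ref{PropArith}. Take $P$ from Proposition~\ref{PropResonance} with $C=C_1+2$. Choose $\delta_0$ small enough for both that proposition and Proposition~\ref{PropSmall}. Since $p_0\ge1$, we get for large $M$
\[
\sum_{m\ge1}w(m)P(m)I(m)\ge(C_1+2)p_0W-W\ge(C_1+1)p_0W .
\]
By partial summation, $\sum_{m\ge1}w(m)e(m\theta)/m$ is bounded independently of $M$ for each $\theta\ne0$ in $\IR/\IZ$. So Proposition~\ref{PropArith} gives
\[
\sum_{m\ge1}w(m)P(m)I(m)\le C_1\sum_{m\ge1}\frac{w(m)P(m)}m=C_1p_0W+O(1).
\]
The two bounds are incompatible as $M\to\infty$. Hence $\overline L^2>0$.\qed

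\section{The Relative Bogomolov Conjecture for Abelian Surfaces}\label{SecConclusion}

We return to the notation at the start of the introduction. Let $\varphi$ be a homomorphism of abelian schemes. Comparing polarizations on the generic fiber shows that $\hat h\circ\varphi\ll\hat h$ over a dense open subset of the base. So the density of $X(\epsilon)$ for all $\epsilon>0$ does not depend on the polarization. It is also preserved by isogenies, by quotients, and by generically finite base change.

\begin{proof}[Proof of Theorem~\ref{MainThm}]
Suppose that $\dim X\le1$. The Relative Bogomolov Conjecture holds for isotrivial abelian schemes by \cite[Proposition~4.1]{DGH}, and for fibered products of elliptic families by \cite[Theorem~1]{Kuehne}. So we may assume that the geometric generic fiber of $\cA$ is simple and cannot be defined over $\IQbar$. Then $S$ and $X$ are curves.

After base change to a cover of $X$ and an isogeny, we may assume that $\cA$ is principally polarized and that $X$ is the image of a non-torsion section $\sigma$. All fibers still have good reduction. We choose a number field $F$ over which these data are defined.

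By Gabber's lemma \cite{Deligne}, after a further finite cover and an extension of $F$, the generic fiber of $\cA$ extends to a semiabelian scheme over a flat projective model $\cY$ over $\cO_F$ of the compactified curve. By resolution of singularities for arithmetic surfaces we may take $\cY$ regular. Every closed point of $\cY$ lies on infinitely many horizontal curves, and hence on the closure of a point of $S$. The fiber at that point of $S$ has potentially good reduction, so the semiabelian fiber at our closed point is abelian. Thus we have an abelian scheme over $\cY$.

The principal polarization extends over the normal scheme $\cY$ by \cite[Proposition~I.2.7]{FC}. After blowing up closed points, $\sigma$ extends as well. We are now in the situation of \S\ref{SubsecSetup}, and Theorem~\ref{ThmPos} gives $\overline L^2>0$.

The bundle $\overline L$ has semipositive curvature and positive degree on the generic fiber. Its degree on a vertical curve is a N\'eron--Tate height over a function field, so it is non-negative. Zhang's inequality \cite[Theorem~5.2]{ZhangPos} therefore applies. It says that for
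\[
\epsilon<\frac{\overline L^2}{2[F:\IQ]\deg L_F}
\]
only finitely many algebraic points have $\overline L$-height at most $\epsilon$. The $\overline L$-height of $s$ is the N\'eron--Tate height of $\sigma(s)$ with respect to $\cL$. This contradicts the density of $X(\epsilon)$ for all $\epsilon>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorSection}]
Let $\varphi$ be the given homomorphism. The multiples of $\varphi\circ\sigma$ are Zariski dense in its target. Apply Theorem~\ref{MainThm} to the curve $\varphi(\sigma(S))$, and use $\hat h\circ\varphi\ll\hat h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmCrit}]
We may assume that $S$ is regular. Then (iii) implies (ii) by \cite[Theorem~1.3]{GH}, and (ii) clearly implies (i).

Assume that (i) holds and that $\mathrm{rank}_{\mathrm{Betti}}(X)<4$. By Gao's criterion \cite[Theorem~1.1]{Gao}, after a finite cover of $S$ there is a quotient of $\cA$, of relative dimension $g'\in\{1,2\}$, with the following property. The closure $X'$ of the image of $X$ in the corresponding universal abelian variety has dimension less than $g'$. The variety $X'$ inherits property (i), and its multiples are dense in the family over its base. If $X'$ is a point, it is torsion by (i), which is impossible. Otherwise $X'$ is a curve and $g'=2$. Over a dense open subset of its base the family has good reduction, and we contradict Theorem~\ref{MainThm}.
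\end{proof}

\end{document}
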